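\documentclass{article}
\usepackage[a4paper,margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{examp}[thm]{Example}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Ad}{Ad}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\AGL}{\mathrm{AGL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\cyc}{\mathrm{cyc}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\DD}{\mathcal{D}}
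\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}

\begin{document}

\title{A functional equation for class numbers of\\ solvable quintic and septic algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Cubic rings are parametrized by binary cubic forms, and the Dirichlet series that counts them has a functional equation, which the Ohno--Nakagawa identity makes self-dual. We construct a parallel theory for solvable fields of degree $q=5$ over $\QQ(i)$ and of degree $q=7$ over $\QQ(\sqrt{-3})$. The forms are replaced by Lagrangian sublattices in a $2q$-dimensional orthogonal representation of $\Sp_{q-1}$. Their class numbers count solvable fields of degree $q$, and so measure the $5$-torsion and $7$-torsion in class groups of cyclic quartic and sextic extensions. We prove that the resulting zeta functions have finitely many poles and satisfy a self-dual functional equation with the gamma factor
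\[
  \frac{\Gamma(1+(q-1)z)^{q-1}\,\Gamma(1+qz)}{\Gamma(1+z)^{q}},\qquad z=s-\tfrac12,
\]
of degree $16$ or $36$. For fundamental discriminants we also obtain an identity of Ohno--Nakagawa type.
\end{abstract}

\section{Introduction}

Two facts underlie most of what is known about the statistics of cubic fields. Cubic rings are the orbits of integral binary cubic forms, and the Dirichlet series counting these orbits has a meromorphic continuation and a functional equation, found by Shintani \cite{Shintani}. The identity of Ohno and Nakagawa \cite{Ohno,Nakagawa} puts that equation in self-dual form. O'Dorney's proof of the identity \cite{OD} describes the class numbers entirely through the class groups of quadratic orders. What makes such a description possible is that $S_3$ is the affine group $\AGL_1(\FF_3)$.

From this point of view the next cases are the groups $\AGL_1(\FF_q)=\FF_q\rtimes\FF_q^\times$ for larger primes $q$. They govern the solvable fields of degree $q$, and the $q$-torsion in class groups of cyclic extensions of degree $q-1$. Class field theory is still available, but the forms have been missing. The parametrizations of fields by prehomogeneous vector spaces \cite{WY,Bhargava} end in degree $5$, and the solvable fields fill only a thin subset of the quintic space. In this paper we supply the forms, and the functional equation, for $q=5$ and $q=7$.

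Put $n=q-1=2r$. Let $K=\QQ(\mu_n)\subset\CC$, with ring of integers $O$ and discriminant $D_K$. Then $q=\varpi\bar\varpi$, where
\[
  \varpi=2-i\quad(q=5),\qquad \varpi=1-2\omega\quad(q=7),\qquad \omega=e^{2\pi i/3}.
\]
Let $H$ be the adjoint group of $\Sp_n$. It has an irreducible orthogonal representation of dimension $2q$, in which we shall exhibit an even unimodular $O$-lattice $L$. The Lagrangian (maximal isotropic) sublattices of $L$ fall into two families, and we fix one of them. Each of its members $W$ has a \emph{discriminant} $\Delta(W)\in O$, a polynomial of degree $2n$ in the pure spinor of $W$. Our class numbers are
\[
  h(m)=\sum_{\substack{W \bmod H(O)\\ \Delta(W)=m}}\frac1{\lvert\Stab_{H(O)}W\rvert}\qquad(0\ne m\in O).
\]

To say what they count, recall Galois's theorem that an extension of degree $q$ is solvable exactly when its permutation representation comes from a homomorphism $\Gal(\bar K/K)\to\AGL_1(\FF_q)$, which is then unique up to conjugacy. We call the linear part $\Gal(\bar K/K)\to\FF_q^\times$ of any such homomorphism its \emph{resolvent character}. Let $\cyc$ be the cyclotomic character modulo $q$. For $a\in K^\times$ let
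\[
  \chi_a(\sigma)=\sigma(\sqrt[n]{a})/\sqrt[n]{a}\bmod\varpi\ \in\FF_q^\times,
  \qquad \kappa_a=\cyc\cdot\chi_{a/\varpi}.
\]
Call $m\in O$ \emph{fundamental} if it is squarefree and prime to $nq$, and if $\kappa_m$ is unramified at the primes dividing $n$. The last requirement is a congruence condition, so fundamental $m$ have positive density.

\begin{thm}\label{thm:param}
\begin{enumerate}[$(a)$]
\item The $H(K)$-orbits of Lagrangians $W$ with $\Delta(W)\neq0$ are in bijection with the conjugacy classes of continuous homomorphisms $\Gal(\bar K/K)\to\AGL_1(\FF_q)$. The resolvent character attached to $W$ is $\kappa_{\Delta(W)}$.
\item If $m$ is fundamental, then $h(m)-1/n$ is the number of isomorphism classes of solvable extensions of $K$ of degree $q$ with resolvent character $\kappa_m$ and discriminant dividing $m^{q-2}\bar\varpi^{\,q}$.
\end{enumerate}
\end{thm}

For fundamental $m$, it follows that $n\,h(m)$ is $1$ or $q$ times the order of the $\kappa_m$-eigenspace of $\Cl(K_m)[q]$, where $K_m$ is the cyclic extension cut out by $\kappa_m$ (Corollary \ref{cor:cl}). Our main result is that these numbers are the coefficients of a zeta function.

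\begin{thm}\label{thm:main}
Let $q=5$ or $7$. The series
\[
  \xi(s)=\prod_{l=0}^{r-1}\zeta_K(2ns-2l)\cdot\sum_{m\neq0}\frac{h(m)}{N(m)^s}
\]
converges for $\Re s>1$ and continues meromorphically to $\CC$. Put
\begin{equation}\label{eq:gamma}
  \gamma(s)=\frac{\Gamma\bigl(1+n(s-\frac12)\bigr)^{n}\,\Gamma\bigl(1+q(s-\frac12)\bigr)}{\Gamma(s+\frac12)^{q}},
  \qquad
  \Lambda(s)=\biggl(\frac{\sqrt{\lvert D_K\rvert}}{2\pi}\biggr)^{n^2s}\gamma(s)\,\xi(s).
\end{equation}
Then $\Lambda$ has finitely many poles, is bounded in vertical strips away from them, and satisfies
\[
  \Lambda(s)=\Lambda(1-s).
\]
\end{thm}

We know of no earlier Dirichlet series with a functional equation whose coefficients measure $5$- or $7$-torsion in class groups of number fields. One consequence is that a smoothed sum of the coefficients of $\xi$ has finitely many main terms and an error smaller than any power of its length. We also prove a reflection identity $h(m)=h(\varepsilon\bar m)$, with $\varepsilon$ a fixed unit, but only for fundamental $m$ (Corollary \ref{cor:refl}). We do not locate the poles inside the critical strip.

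The closest earlier work is as follows. Over algebraically closed fields, the dense orbits that we use, and their stabilizers, appear in Rizzoli's classification \cite[Table 1]{Rizzoli}, which also records that the two families differ in characteristic $q$. We need the group schemes at every prime, and so give an independent treatment. Series such as $\xi$ belong to F.~Sato's framework of Eisenstein series on weakly spherical spaces \cite{FSato}. Our way of avoiding singular orbits is adapted from M.~Sato and Shintani \cite{SS}, with intertwining operators serving as Fourier transforms, as in Braverman and Kazhdan \cite{BK}. Reflection theorems over number fields, and for quartic rings, are due to O'Dorney \cite{OD2,OD3}.

The choice of $q$ was suggested by Nichols algebras. Chang \cite{Chang} points out that those attached to the transpositions in $S_3$, $S_4$, $S_5$ have top degrees $4$, $12$, $40$, the dimensions of the spaces parametrizing rings of these ranks. Gra\~na found finite-dimensional Nichols algebras for $\AGL_1(\FF_5)$ and $\AGL_1(\FF_7)$ as well, with Hilbert series $(1-t^n)^n(1-t^q)/(1-t)^q$ (see \cite{HLV}). The reader will recognize the shape of \eqref{eq:gamma}. No Nichols algebra enters the proofs.

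\begin{examp}
Setting $q=3$ in the formula for $\gamma$ gives a constant times $432^s\,\Gamma(s)^2\Gamma(s-\frac16)\Gamma(s+\frac16)$, in which we see Shintani's gamma factor. For $q=5$ we get a constant times
\[
  (2^{32}5^5)^s\,\Gamma(s)^4\,\Gamma(s-\tfrac14)^4\,\Gamma(s+\tfrac14)^4\,
  \Gamma(s-\tfrac3{10})\Gamma(s-\tfrac1{10})\Gamma(s+\tfrac1{10})\Gamma(s+\tfrac3{10}).
\]
\end{examp}

\subsection{Outline of the proof}
There are four steps.
\begin{enumerate}
\item Define $\Delta$, and find the orbits and stabilizers on $\{\Delta\ne0\}$ in every characteristic (Section \ref{sec:disc}).
\item Translate this into Galois cohomology, proving Theorem \ref{thm:param} (Section \ref{sec:fields}).
\item Evaluate the archimedean zeta integral (Section \ref{sec:gamma}). It is governed by a polynomial of degree $n^2$, whose roots we determine from an inequality and a congruence modulo $q$.
\item Integrate a Siegel Eisenstein series on $\SO_{2q}$ over $H$, proving Theorem \ref{thm:main} (Section \ref{sec:finish}).
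\end{enumerate}

\section{Basic notions}\label{sec:basic}

If $q=5$, let $V_1$ have basis $e_a$ $(a\in\FF_5)$, with the symmetric form $(e_0,e_0)=-1$ and $(e_a,e_{-a})=1$ for $a\ne0$. We take $H$ to be the special orthogonal group of $\frac12(x,x)$ on the $O$-span of $(1+i)e_0,e_1,\dots,e_4$. If $q=7$, let $V_1$ have basis $e_a$ $(a\in\FF_7^\times)$, with the alternating form $(e_a,e_{-a})=\bigl(\frac a7\bigr)$. We take $H$ to be the projective similitude group of the $O$-span of the $e_a$. All pairings not listed are zero.

In both cases $H$ is split adjoint over $O$, of rank $r$ and dimension $d=qr$. Let $\fh$ be its Lie algebra and $T$ its diagonal torus, and let $\epsilon_a$ be the weight of $e_a$, so that $\epsilon_{-a}=-\epsilon_a$.

We write $e_ae_b$ for $e_a\wedge e_b$ and give $\Lambda^2V_1$ the symmetric form
\[
  B(xy,x'y')=(x,x')(y,y')-(x,y')(y,x').
\]
For $q=5$ let $V=\Lambda^2V_1$. For $q=7$ let $V$ be the kernel of contraction on $\Lambda^2V_1$, twisted by the inverse of the similitude character. For $a\in\FF_q^\times$ define
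\[
\begin{array}{c|ccc}
 & u_a & v_a & w_0\\ \hline
q=5 & e_0e_a & e_{2a}e_{-a} & (e_1e_4+i\,e_2e_3)/(1+i)\\[2pt]
q=7 & e_{2a}e_{-a} & e_{3a}e_{-2a} & (e_1e_6+\omega\,e_2e_5+\omega^2e_4e_3)/(1-\omega)
\end{array}
\]
and let $L$ be the $O$-span of the $u_a$, the $v_a$, $w_0$ and $\bar w_0$. The only nonzero pairings among these are
\[
  B(u_a,u_{-a})=-1,\qquad B(v_a,v_{-a})=1,\qquad B(w_0,\bar w_0)=\pm1,
\]
so $L$ is a sum of $q$ hyperbolic planes.

The lattice $L$ is stable under $H$. For $q=7$ it equals $L_0+(1-\omega)L_0^\vee$, where $L_0$ consists of the elements of $V$ with integral coordinates. For $q=5$, $V$ is the adjoint representation, with long root vectors $v_a$ and short root vectors $(1+i)u_a$. The zero weight space of $L$ contains the coroots, and on it the long roots take values in $O$ and the short roots in $(1+i)^{-1}O$. As $2\mid(1+i)^2$, the root vectors and their divided squares preserve $L$.

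Let $G=\SO(L)$, with Lie algebra $\fg$. The Lagrangians of $L$ form two smooth projective $O$-schemes $P^\pm$ of relative dimension $d$. Complex conjugation preserves $H$ and $L$ and interchanges $P^+$ with $P^-$. Our chosen family $P^+$ is the one containing
\[
  W_0=\bigoplus_{a\in\FF_q}O\,w_a,\qquad\text{where } w_a=u_a+v_a\text{ for }a\neq0.
\]
Let $t\in\mu_q$ act by $e_a\mapsto t^ae_a$. Let $c\in\FF_q^\times$ act by $e_a\mapsto\bigl(\frac c5\bigr)e_{ca}$ if $q=5$, and by $e_a\mapsto e_{ca}$ if $q=7$. This defines a finite flat subgroup scheme
\[
  F=\mu_q\rtimes\FF_q^\times\subset H
\]
that stabilizes $W_0$. No root is trivial on $\mu_q$ and no nontrivial Weyl element centralizes it, so its centralizer is $T$.

\subsection{Pure spinors}
The half-spin lattices $S^\pm$ are the even and odd parts of the exterior algebra on half of a hyperbolic basis. There are embeddings $P^\pm\subset\mathbb P(S^\pm)$, and the punctured cones $X^\pm$ over them consist of the \emph{pure spinors}. The Picard group of each fiber of $P^\pm$ is generated by $\OO(1)$. The tangent space at $W$ is $\Lambda^2W^*$, and its determinant is $\OO(2n)$. Since $q$ is odd, $S^+$ and $S^-$ are dual, and two pure spinors have $\pair xy\ne0$ exactly when their Lagrangians are transverse. Each $W\in P^\pm(O)=P^\pm(K)$ has a primitive spinor $x_W$, unique up to $O^\times=\mu_n$.

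We use the Hermitian norms induced by making the $e_a$ orthonormal. Our basis of $L$ is then orthonormal, and the unitary elements form maximal compact subgroups $H_c\subset H(\CC)$ and $G_c\subset G(\CC)$.

One construction will recur. Suppose that the nonzero weights of $L$ are partitioned into sets $\pm A_1,\dots,\pm A_k$, and write $L_A$ for the sum of the weight spaces in $A$. Take nonzero $t_j\in L_{A_j}$. The vectors $t_j$, their annihilators in $L_{-A_j}$, and one of $w_0,\bar w_0$ span a Lagrangian in $P^+$, with spinor
\begin{equation}\label{eq:toric}
  t_1\otimes\dots\otimes t_k.
\end{equation}
Here the basis vector indexed by $\alpha\in A_j$ contributes the weight $\alpha-\frac12\sum_{\alpha'\in A_j}\alpha'$. For instance, $W_0$ arises from $r$ sets of size $2$, with each $t_j=(1,1)$. Its spinor $x_0$ thus has $\|x_0\|^2=2^r$.

\section{Lagrangians and their discriminants}\label{sec:disc}

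The derivative of the action of $H$ at $W$ is the map
\[
  \fh\to\Lambda^2W^*,\qquad X\mapsto\bigl((w,w')\mapsto B(Xw,w')\bigr),
\]
between modules of the same rank $d$. Its determinant $\delta$ is an invariant section of $\OO(2n)$. A change of $O$-basis of $W$ multiplies $\delta(W)$ by the $n$th power of a unit, which is $1$. So $\delta(W)\in O$ depends only on the $H(O)$-orbit of $W$.

\begin{lem}\label{lem:det}
The stabilizer of $W_0$ in $T$ is $\mu_q$, and $\delta(W_0)$ is a unit times $q\varpi^n$.
\end{lem}
\begin{proof}
The stabilizer in $T$ is the common kernel of the differences $\theta_a$ between the weights of $v_a$ and $u_a$. In the basis $\epsilon_1,\dots,\epsilon_r$, the characters $\theta_1,\dots,\theta_r$ are
\[
  (-2,1),\ (-1,-2)\qquad\text{or}\qquad(1,-2,1),\ (-1,1,2),\ (2,1,1).
\]
The determinants are $5$ and $-14$, while the root lattice has index $1$ or $2$. So the stabilizer has order $q$.

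The grading by $\mu_q$ splits the matrix defining $\delta(W_0)$ into $q$ blocks of size $r$. The block of degree $0$ is given by $B(Xw_a,w_{-a})=\theta_a(X)$ and has determinant $\pm q$. The other blocks are permuted by $\FF_q^\times$, so it is enough to treat degree $1$.

For $q=5$ the root vectors of degree $1$ are $(e_1\mapsto e_2,\ e_3\mapsto-e_4)$ and $(e_4\mapsto(1+i)e_0,\ e_0\mapsto(1+i)e_1)$. We evaluate them on $(w_1,w_3)$ and $(w_4,w_0)$. For $q=7$ they are $(e_1\mapsto e_2,\ e_5\mapsto-e_6)$, $(e_2\mapsto e_3,\ e_4\mapsto e_5)$ and $(e_3\mapsto e_4)$. We evaluate them on $(w_1,w_5)$, $(w_2,w_4)$ and $(w_6,w_0)$. The results are
\[
  \begin{vmatrix}-1&i\\1+i&-1\end{vmatrix}=2-i,\qquad
  \begin{vmatrix}1&-1&1\\-1&0&-\omega\\-1&-1&0\end{vmatrix}=1-2\omega.\qedhere
\]
\end{proof}

\begin{lem}\label{lem:modq}
Modulo $\bar\varpi$, the scheme-theoretic stabilizer $\Sigma$ of $W_0$ is $F$, and $\delta$ vanishes identically.
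\end{lem}
\begin{proof}
The blocks of nonzero degree are invertible modulo $\bar\varpi$, so $\Sigma$ has the same Lie algebra as $\mu_q$. Thus $\mu_q$ is the Frobenius kernel of $\Sigma$, and is normal. The kernel of $\Sigma\to\Aut\mu_q=\FF_q^\times$ is $\Sigma\cap T=\mu_q$, whence $\Sigma=F$. The orbit of $W_0$ is therefore dense, and $\delta$ vanishes on it.
\end{proof}

We can now define the \emph{discriminant} $\Delta$ as the unit multiple of $\delta/\bar\varpi$ for which $\Delta(W_0)=\varpi^q$. Let $U\subset P^+$ be the open subscheme where $\Delta$ is invertible.

Suppose that a geometric fiber of $P^+$ contains a point with finite stabilizer. Its orbit is open and affine, so the complement is a divisor. Two distinct invariant prime divisors would yield a nonconstant invariant rational function, because the Picard group is $\ZZ$. So the complement is irreducible, and it is the zero set of every nonzero invariant form of positive degree. By the two lemmas, each geometric fiber of $U$ away from $\varpi$ is therefore a single orbit. The next lemma takes care of $\varpi$.

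\begin{lem}\label{lem:line}
\begin{enumerate}[$(a)$]
\item The maximum of $\lvert\Delta\rvert^2$ on the unit vectors of $X^+(\CC)$ is $q^q2^{-n^2}$, and it is attained at $x_0/\|x_0\|$.
\item There is a line $t\mapsto W(t)$ in $P^+$, defined over $O$, on which $\Delta=ct$, where $N(c)=64$ if $q=5$ and $N(c)=432$ if $q=7$. It is fixed pointwise by an element $g_0\in T(O)$ of order $n$.
\end{enumerate}
\end{lem}
\begin{proof}
We use the theorem of Kempf and Ness \cite{KN}: a vector at which the moment map vanishes has a closed orbit and has the least norm in it. The moment map at $x_0$ is fixed by $F(\CC)\subset H_c$. Since $F(\CC)$ fixes no nonzero element of $\fh_\CC$, part (a) follows.

For (b), apply construction \eqref{eq:toric} to the following sets.
\[
\begin{array}{c|l|l}
 & \text{sets }A_j & \text{exponents}\\ \hline
q=5 & \{\epsilon_1-\epsilon_2,\ \epsilon_2,\ -\epsilon_1-\epsilon_2\},\ \{\epsilon_1\} & (1,2,5),\ (8)\\[2pt]
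q=7 & \{\epsilon_2+\epsilon_3,\ \epsilon_1-\epsilon_3,\ -\epsilon_1-\epsilon_2\},\ \{\epsilon_1-\epsilon_2,\ \epsilon_2-\epsilon_3\},\ \{\epsilon_1+\epsilon_3\} & (1,4,7),\ (3,9),\ (12)
\end{array}
\]
We get an $r$-dimensional family on which $T$ has a dense orbit. The restriction of $\Delta$ is $T$-invariant and has degree $2n$ in each $t_j$. It is therefore $c$ times the one monomial of weight zero, for some $c\in O$; the exponents $e$ of that monomial are in the table.

Let $g_0$ be the value at $e^{2\pi i/n}$ of the cocharacter $(2,1)$ or $\frac12(5,3,1)$. It is regular, and it acts on each $L_{A_j}$ by a scalar, so it fixes the family pointwise. Take the unit spinor whose coordinates are $\sqrt{e/2n}$. Its moment map lies in the Lie algebra of $T$, being fixed by $g_0$, and it vanishes because the monomial has weight zero. So the orbit is closed, $\Delta$ does not vanish on it, and the maximum in (a) is attained here too. Hence
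\[
  \lvert c\rvert^2=q^q\,2^{-n^2}\prod_e(2n/e)^e,
\]
which is $64$ or $432$. To obtain $W(t)$, set the first coordinate equal to $t$ and all the others equal to $1$.
\end{proof}

\begin{prop}\label{prop:U}
\begin{enumerate}[$(a)$]
\item Every geometric fiber of $U$ is a single nonempty $H$-orbit.
\item Let $R$ be a complete discrete valuation ring over $O$. An element of $H(\operatorname{Frac}R)$ that carries one point of $U(R)$ to another lies in $H(R)$.
\item The stabilizers of points of $U$ are finite and flat, and \'etale away from $\bar\varpi$. Over $O[1/\varpi]$ we have $U=H/F$.
\end{enumerate}
\end{prop}
\begin{proof}
As $\varpi\nmid c$, the determinant $\delta$ is not identically zero modulo $\varpi$. So that fiber has points with finite stabilizer, which completes (a).

For (b), the Cartan decomposition reduces us to an element $\lambda(t)$, with $\lambda$ a cocharacter and $t$ a uniformizer. After adjoining $\sqrt t$, it carries a primitive spinor $x$ to a multiple of a primitive spinor. The multiplier is a unit, since both discriminants are. Hence the reduction of $x$ has no negative $\lambda$-weights. Its limit under $\lambda$ exists, has the same nonzero discriminant, and is fixed by $\lambda$. Stabilizers being finite, $\lambda=0$.

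For (c), the map $H\times U\to U\times U$ is quasi-finite between regular schemes of equal dimension, and so is flat. By (b) it is proper. Its degree is the order of $F$, by Lemma \ref{lem:modq}, and it is \'etale where $\delta$ is invertible.
\end{proof}

\section{$h$ and solvable fields}\label{sec:fields}

\begin{proof}[Proof of Theorem \ref{thm:param}(a)]
The argument works equally well over any field containing $K$. By Proposition \ref{prop:U}, the orbits form the kernel of $H^1(K,F)\to H^1(K,H)$. Now $F$ is the inner twist of the constant group $\AGL_1(\FF_q)$ by $\cyc$. Multiplication by $\cyc$ therefore identifies $H^1(K,F)$ with the set of conjugacy classes of homomorphisms $\rho\colon\Gal(\bar K/K)\to\AGL_1(\FF_q)$. The stabilizer of a point is $\AGL_1(\FF_q)$, on which the Galois group acts by conjugation through $\rho$.

The resolvent character of $W$ is $\cyc$ times the character that describes the fiber at $W$ of the cyclic cover $H/\mu_q\to U$. By Lemma \ref{lem:line}(b), the irreducible divisor $\Delta=0$ is reduced. So $U_{\bar K}$ has Picard group $\ZZ/2n$ and only constant units, and its one connected cyclic cover of degree $n$ is obtained by extracting an $n$th root of $\Delta$. The cover $H/\mu_q$ splits at $W_0$, and so does the cover given by $\sqrt[n]{\Delta/\varpi}$, so the two agree over $K$. Thus the resolvent character is $\cyc\cdot\chi_{\Delta(W)/\varpi}^{\pm1}$, with a sign independent of $W$.

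To find the sign, take a point of $U(O_\varpi)$; one exists by Lang's theorem and Hensel's lemma. Its stabilizer is finite \'etale, so its resolvent character is unramified. As $\cyc=\chi_\varpi$ on the inertia group at $\varpi$, the sign is $+$.

Finally we show that every class occurs. Since $H^1(K,\Sp_n)$ is trivial, the only obstruction lies in $H^2(K,\mu_2)$. The double cover of $F$ splits uniquely over $\mu_q$, so the obstruction depends only on the resolvent character. But every character is $\kappa_m$ for some $m$, and this one is realized by $W(m/c)$.
\end{proof}

For the integral orbits we must extend Proposition \ref{prop:U}(b) slightly.

\begin{lem}\label{lem:val1}
Let $v\nmid nq$ be a prime, and let $W,W'\in P^+(O_v)$ have discriminants of valuation $1$. Any $g\in H(K_v)$ with $gW=W'$ lies in $H(O_v)$.
\end{lem}
\begin{proof}
We may work over the completed maximal unramified extension $R$ of $O_v$. Modulo $v$, the map $\fh\to\Lambda^2W^*$ has rank $d-1$. So the orbit of the reduction of $W$ is dense in the irreducible divisor $\Delta=0$. The same holds for $W(t)$ when $t$ is a uniformizer, and we may assume that $W\equiv W(0)$.

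The map $(g,t)\mapsto gW(t)$ is smooth at $(1,0)$ in the special fiber, since $d\Delta$ kills the image of $\fh$ but not the direction of the line. By Hensel's lemma, $W$ is $H(R)$-conjugate to some $W(t)$ with $t$ a uniformizer. The same is true of $W'$.

Any two such $W(t)$ are conjugate under $T(R)$. Indeed, $T$ acts on the family of Lemma \ref{lem:line} through an isogeny whose degree divides $nq$, which is invertible in $R$. So we may assume that $g$ stabilizes $W(t)$. The homomorphism $\rho$ attached to $W(t)$ has cyclic image and surjective linear part, so its centralizer has order $n$. Hence $g$ is a power of $g_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:param}(b)]
Fix a rational orbit $H(K)W$ whose homomorphism $\rho$ has resolvent character $\kappa_m$. The discriminants of its members lie in $mK^{\times n}$, so a discriminant with the same valuations as $m$ equals $m$. As $H$ is split and $O$ is a principal ideal domain, $H$ has class number one. The integral orbits of discriminant $m$ in $H(K)W$ thus correspond, with their stabilizers, to the orbits of $\Stab_{H(K)}W$ on
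\[
  \prod_v\bigl\{g\in H(K_v)/H(O_v):v(\Delta(g^{-1}W))=v(m)\bigr\}.
\]
Each factor has at most one element, by Proposition \ref{prop:U}(b) and Lemma \ref{lem:val1}. We decide when it is nonempty.
\begin{itemize}
\item Let $v\nmid m\bar\varpi$. Over $O_v$, the scheme $U$ is the quotient of $H$ by a finite \'etale form of $\AGL_1(\FF_q)$. This group has trivial center, and $H$-torsors over $O_v$ are trivial by Lang's theorem. So the condition is that $\rho$ be unramified at $v$.
\item Let $v\mid m$. Then $\kappa_m$ is surjective on inertia, so $H^1(K_v,\FF_q(\kappa_m))=0$. Hence $W$ is locally conjugate to $W(m/c)$, and there is no condition. The algebra of degree $q$ attached to $\rho$ has discriminant exponent $q-2$.
\item Let $v=\bar\varpi$. The condition is that the class of $W$ extend to a flat $F$-torsor over $O_v$. Here $\FF_q(\kappa_m)$ is an unramified twist of $\mu_q$. Over an unramified extension of $K_v=\QQ_q$ of degree prime to $q$, the algebra is therefore given by a polynomial $x^q-u$, and the condition is that $u$ can be taken to be a unit. The discriminant exponent is at most $q$ if it can, and is $2q-1$ if it cannot.
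\end{itemize}
Together the conditions say that the discriminant divides $m^{q-2}\bar\varpi^{\,q}$. There is one intransitive $\rho$, namely $\kappa_m$ itself. It satisfies the conditions and has a centralizer of order $n$. The others correspond to fields, and they have trivial centralizer because $\kappa_m\neq1$.
\end{proof}

\section{Interlude: Class groups and reflection}

Let $m$ be fundamental, and let $K_m/K$ be the cyclic extension of degree $n$ cut out by $\kappa_m$. The local conditions just found define a subgroup $\Sel(m)\subseteq H^1(K,\FF_q(\kappa_m))$. Each field accounts for $n$ of its nonzero elements, so
\[
  n\,h(m)=\lvert\Sel(m)\rvert.
\]
The local condition at $\bar\varpi$ is a group of order $q$, since the units modulo $q$th powers in an unramified extension of $\QQ_q$ form the regular representation of its Galois group.

\begin{cor}\label{cor:cl}
For fundamental $m$, the ratio of $n\,h(m)$ to the order of the $\kappa_m$-eigenspace of $\Cl(K_m)[q]$ is $1$ or $q$.
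\end{cor}
\begin{proof}
By class field theory, that order is the number of classes in $H^1(K,\FF_q(\kappa_m))$ that become everywhere unramified over $K_m$. Since $\kappa_m$ is ramified at $\bar\varpi$, these are the elements of $\Sel(m)$ that are locally trivial there.
\end{proof}

\begin{cor}\label{cor:refl}
There is a unit $\varepsilon\in O^\times$ such that $h(m)=h(\varepsilon\bar m)$ for all fundamental $m$.
\end{cor}
\begin{proof}
By Kummer theory and a comparison on inertia groups, $\cyc=\chi_{\varpi/(\varepsilon\bar\varpi)}$ for some unit $\varepsilon$. The Tate dual of $\FF_q(\kappa_m)$ has character $\chi_{m/\varpi}^{-1}$, which complex conjugation carries to $\chi_{\bar m/\bar\varpi}=\kappa_{\varepsilon\bar m}$. Flat local conditions for Cartier dual groups annihilate each other exactly \cite[III.1]{Milne}, so the dual Selmer group is carried to $\Sel(\varepsilon\bar m)$.

Neither module has global invariants. By the Greenberg--Wiles formula \cite[8.7.9]{NSW}, the ratio of the orders of the two Selmer groups is therefore the product over all places of the order of the local condition divided by that of the local $H^0$. The factors are $q$ at $\bar\varpi$, $1/q$ at infinity, and $1$ elsewhere.
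\end{proof}

\begin{rem}
This is the counterpart of the Ohno--Nakagawa identity for fundamental discriminants. We expect it to hold for all $m$, but have not proved this. The self-duality in Theorem \ref{thm:main} will come from complex conjugation instead.
\end{rem}

\section{The gamma factor}\label{sec:gamma}

From now on varieties are taken over $\CC$. Write $\Delta^+=\Delta$, and let $\Delta^-$ be its conjugate on $X^-$. Let $I^\pm(s)$ be the space of smooth functions on $X^\pm$ with $\phi(tx)=\lvert t\rvert^{-4ns}\phi(x)$. It contains $\phi^\circ_s(x)=\|x\|^{-4ns}$. The symbol $\int dx$ denotes the average over unit vectors, which is a $G$-invariant functional on $I^\pm(1)$. Put
\[
  Z^\pm(\phi,s)=\int\phi(x)\,\lvert\Delta^\pm(x)\rvert^{2s-2}\,dx,\qquad J(s)=Z^\pm(\phi_s^\circ,s).
\]
These integrals converge for $\Re s\ge1$ and continue meromorphically \cite{Bernstein}. Since $\lvert\Delta\rvert^{-2}dx$ is an invariant measure on the open orbit, we can normalize the Haar measure so that
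\begin{equation}\label{eq:orbit}
  \int_{H(\CC)}\phi(gx)\,dg=\lvert\Delta^\pm(x)\rvert^{-2s}Z^\pm(\phi,s)\qquad(\phi\in I^\pm(s),\ \Delta^\pm(x)\ne0).
\end{equation}
The goal of this section is the following evaluation, which has the form of a Macdonald--Mehta integral.

\begin{thm}\label{thm:J}
For some constant $C>0$, we have $J(s)=C\,\gamma(s)\big/\prod_{l=0}^{r-1}\Gamma(2ns-2l)$.
\end{thm}

\subsection{An inequality}

\begin{lem}\label{lem:decay}
Let $\lvert\Re s-\frac12\rvert\le\frac1{2n}$ and $\phi\in I^\pm(s)$. Then
\begin{equation}\label{eq:coef}
  \int_{H(\CC)}\int\phi(gx)\,dx\,dg=Z^\pm(\phi,s)\,J(1-s),
\end{equation}
and all three integrals converge absolutely.
\end{lem}
\begin{proof}
By \eqref{eq:orbit}, Tonelli's theorem and convexity, it suffices to show that the left side is finite for $\phi=\phi^\circ_s$ and $s=\frac12\pm\frac1{2n}$. The inner integral is then the spherical function of $G(\CC)$ with parameter $\nu=(ns-j)_{0\le j\le n}$. For a real cocharacter $\lambda$, Harish-Chandra's estimate \cite[Prop.~7.15]{Knapp} bounds its value at $\exp\lambda$ by a polynomial times
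\[
  \exp\bigl(-2\pair{\rho_G-\nu^+}{\lambda^+}\bigr),\qquad\rho_G=(n,\dots,1,0),
\]
where $+$ marks the $G$-dominant representative. For $\lambda$ coming from $T$, the last coordinate of $\lambda^+$ is $0$. The other coordinates of $\rho_G-\nu^+$ are $\frac12(3,3,1,1)$ or $\frac12(5,5,3,3,1,1)$.

Take $\lambda_1\ge\dots\ge\lambda_r\ge0$. By the rearrangement inequality we get a lower bound for the pairing by listing the positive weights of $V$ in any order. We use
\[
  (\lambda_1+\lambda_2,\ \lambda_1,\ \lambda_1-\lambda_2,\ \lambda_2)\quad\text{or}\quad
  (\lambda_1+\lambda_2,\ \lambda_1+\lambda_3,\ \lambda_1-\lambda_3,\ \lambda_2+\lambda_3,\ \lambda_1-\lambda_2,\ \lambda_2-\lambda_3),
\]
and obtain $\frac12(7\lambda_1+3\lambda_2)$ or $7\lambda_1+4\lambda_2+2\lambda_3$. In Cartan coordinates the Haar measure of $H(\CC)$ has density $O(e^{2\sigma(\lambda)})$, where $\sigma(\lambda)$, the sum of the positive roots, is $3\lambda_1+\lambda_2$ or $6\lambda_1+4\lambda_2+2\lambda_3$. So the integral converges.
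\end{proof}

\subsection{The $b$-function}

On a vector space one would now apply a differential operator with constant coefficients. The cone of pure spinors carries a substitute, of a kind that goes back to Goncharov \cite{Goncharov}. Put $\beta(k)=k(k+2)\cdots(k+n-2)$.

\begin{lem}\label{lem:op}
To each homogeneous polynomial $Q$ of degree $e$ on $X^-$ there corresponds an algebraic differential operator $Q(\partial)$ on $X^+$, of order at most $re$, such that for all $y\in X^-$ and $k\in\CC$,
\begin{equation}\label{eq:op}
  Q(\partial)\pair{\cdot}{y}^k=\beta(k)\beta(k-1)\cdots\beta(k-e+1)\,Q(y)\,\pair{\cdot}{y}^{k-e}.
\end{equation}
The same holds with $X^+$ and $X^-$ interchanged.
\end{lem}
\begin{proof}
It suffices to treat linear $Q$. A standard chart of $X^+$ consists of the spinors $t\exp(u)$, with $u$ a skew $q\times q$ matrix. For generic $y$, the function $\pair{\cdot}{y}$ is $t$ times the Pfaffian of a translate of $u$ bordered by a constant vector $(y_1,\dots,y_q)$. The Cayley identity for Pfaffians \cite{CSS} says that
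\[
  t^{-1}\operatorname{Pf}(\partial/\partial u_{ij})_{i,j\le n}
\]
satisfies \eqref{eq:op} with $Q(y)=\pm y_q$, which is a linear form on $S^-$.

The linear forms $Q$ that admit an operator on this chart are stable under $\fg$, as we see by taking commutators. By irreducibility they are all the linear forms. The operator is unique, because the functions $\pair{\cdot}{y}^k$ with $k\in\ZZ_{\ge0}$ span the coordinate ring. So the operators on the translates of the chart glue together.
\end{proof}

By invariance there is a polynomial $b$, of degree at most $2nr=n^2$, such that
\[
  \Delta^-(\partial)\,\Delta^{s+1}=b(s)\,\Delta^s.
\]

\begin{lem}\label{lem:b}
The polynomial $b$ has degree $n^2$. If its roots are $-1-a_i$, then
\begin{equation}\label{eq:Jform}
  J(s)=C A^s\prod_{i=1}^{n^2}\Gamma(s+a_i)\Big/\prod_{l=0}^{r-1}\Gamma(2ns-2l),
\end{equation}
where $A=q^qn^{n^2}$, $\sum_i a_i=0$, and $\Re a_i>-\frac12+\frac1{2n}$ for all $i$.
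\end{lem}
\begin{proof}
The polynomials of degree $k$ on $X^+$ form an irreducible representation, of dimension
\[
  d_k=\prod_{0\le i<j\le n}\frac{k+i+j}{i+j}.
\]
Give it the invariant inner product in which $\pair{\cdot}{y}^k$ has squared norm $\beta(1)\cdots\beta(k)\|y\|^{2k}$. By \eqref{eq:op}, the adjoint of multiplication by a linear form is the operator attached to the conjugate linear form. So the adjoint of multiplication by $\Delta$ is a constant times $\Delta^-(\partial)$, and the squared norm of $\Delta^j$ is $A_0^j\,b(0)\cdots b(j-1)$ for some $A_0$. In particular, $b$ is a multiple of a real polynomial.

By Schur orthogonality, the squared $L^2$ norm is obtained on dividing by $\beta(1)\cdots\beta(k)\,d_k$. The numbers $i+j$ fill out the intervals $[2l+1,\,2n-2l-1]$ for $0\le l<r$, so this divisor is a constant times $\prod_l\Gamma(k+2n-2l)$. Taking $k=2nj$ gives \eqref{eq:Jform} at $s=j+1$, with $\deg b$ factors in the numerator and with some constant $A$.

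Next apply Laplace's method to \eqref{eq:orbit} with $x=x_0$. By Kempf--Ness and the finiteness of the stabilizer, $\|gx_0\|$ is a proper function on the $d$-dimensional space $H_c\backslash H(\CC)$, with a unique minimum, which is nondegenerate. Lemma \ref{lem:line}(a) then gives
\[
  J(s)\asymp(q^q2^{-n^2})^s\,s^{-d/2}\qquad(s\to+\infty).
\]
Comparison with Stirling's formula forces $\deg b=n^2$ and $A=q^qn^{n^2}$. The power of $s$ that it yields is $\sum a_i-\frac12n^2+r(r-1)+\frac12r=\sum a_i-\frac12d$, so $\sum a_i=0$.

After division by $(q^q2^{-n^2})^s$, both sides of \eqref{eq:Jform} are bounded in a right half-plane, so they agree by Carlson's theorem. Finally, $J$ is locally bounded on $\Re s\ge\frac12-\frac1{2n}$ by Lemma \ref{lem:decay}, and the denominator of \eqref{eq:Jform} has no poles there. Hence the numerator has none either.
\end{proof}

\subsection{A congruence}

It remains to find the $a_i$ modulo $1$. We shall interpret them through monodromy, and then compare with the fixed points of $\mu_q$, in the manner of Smith theory. Let $y_0\in X^-$ be the spinor of $\bar W_0$, and put
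\[
  Y=\{[x]\in U:\pair x{y_0}\ne0\},\qquad f=\Delta(x)/\pair x{y_0}^{2n}\colon\ Y\to\CC^\times.
\]
Let $\eta=\delta^{-1}$ be the $H$-invariant volume form on $U$, and let $\eta_s$ be the class of $f^s\eta$ in the de Rham cohomology $H^d(Y,f^s)$ twisted by $f^s$.

We first describe the fixed locus $Y^{\mu_q}$. A fixed Lagrangian transverse to $\bar W_0$ has one line in each degree $a\in\FF_q$. It therefore has the form \eqref{eq:toric} for the same sets as $W_0$, say with $t_j=(p_j,p'_j)$. By $T$-invariance $\Delta$ is a multiple of $\prod(p_jp_j')^n$, while $\pair x{y_0}$ is a multiple of $\prod(p_j-p_j')$. So
\begin{equation}\label{eq:fixed}
  Y^{\mu_q}\cong(\CC\setminus\{0,1\})^r,\qquad f=\text{const}\cdot\prod_{j=1}^r p_j^n(1-p_j)^n.
\end{equation}

\begin{lem}\label{lem:rank1}
For transcendental $s$, the cohomology $H^*(Y,f^s)$ is one-dimensional, spanned by $\eta_s$, and
\begin{equation}\label{eq:shift}
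  \eta_{s+1}=\mathrm{const}\cdot\frac{b(-s-1)}{\prod_{j=0}^{2n-1}\beta(-2ns-j)}\,\eta_s.
\end{equation}
\end{lem}
\begin{proof}
Put $k=-2ns$. We use the localization theorem \cite{BB}, \cite[I.6]{Bien} in the following form. If $\DD_k$ is the sheaf of differential operators on $\OO(k)$ over $P^\pm$, with $k\notin\QQ$, then taking global sections is an equivalence from quasi-coherent $\DD_k$-modules to $\Gamma(\DD_k)$-modules, and $\fg$ generates $\Gamma(\DD_k)$.

Let $\mathcal Y\subset U\times P^-$ be the affine open set where $\pair xy\neq0$. Form its de Rham complex in the $x$-direction, twisted by $\Delta(x)^s\pair xy^k$, and push it forward to $P^-$. This gives a complex $\mathcal C$ of $\OO$-flat $\DD_k$-modules, whose fiber at $y_0$ computes $H^*(Y,f^s)$.

To find the global sections of $\mathcal C$, push forward to $U$ instead. We claim that the pushforward of $\OO_{\mathcal Y}\,\Delta(x)^s\pair xy^k$ is free over $\DD_U$ on the indicated generator. Take coordinates $u$ on the standard chart centered at a point of $U$, and coordinates $z$ on the opposite chart of $P^-$. Then $\pair xy=1+\sum u_{ij}z_{ij}+\cdots$, each term having equal degrees in $u$ and $z$. If $Q$ is homogeneous of degree $e$, the value of $Q(\partial/\partial u)\pair xy^k$ at $u=0$ is thus homogeneous of degree $e$ in $z$. It equals $k^eQ(z)$ plus lower powers of $k$. For transcendental $k$ this is a bijection on polynomials, which proves the claim.

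The de Rham complex of $\DD_U$ resolves the canonical sheaf. So $\Gamma(\mathcal C)$ has cohomology only in degree $d$, where it is the $\fg$-module $\OO(U)\Delta^s\eta$. Now $\OO[1/\Delta]\Delta^s\eta$ is generated by $\Delta^s\eta$ over the twisted differential operators on $P^+$, by the existence of the Bernstein polynomial \cite{Bernstein}. Apply localization first on $P^+$ and then on $P^-$. We find that $\mathcal C$ has a single cohomology sheaf, generated over $\DD_k$ by the $\fh$-invariant section $\eta_s(y)=[\Delta(x)^s\pair xy^k\eta]$.

On the open orbit in $P^-$, the algebra $\fh$ spans the tangent bundle. So there the sheaf is either zero, or isomorphic to $\OO\cdot\Delta^-(y)^{-s}$ with $\eta_s(y)$ corresponding to $\Delta^-(y)^{-s}$. In either case it is flat, and its fiber at $y_0$ is $H^*(Y,f^s)$. This is not zero, because the Euler characteristic satisfies $\chi(Y)\equiv\chi(Y^{\mu_q})=(-1)^r\pmod q$.

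Finally, apply the operator $\Delta^-(y)\Delta(\partial)$ in the variable $y$. It multiplies $\Delta^-(y)^{-s}$ by a constant times $b(-s-1)$. By \eqref{eq:op}, it multiplies $\pair xy^k$ by $\Delta^-(y)\Delta(x)\pair xy^{-2n}\prod_j\beta(k-j)$. Setting $y=y_0$ gives \eqref{eq:shift}.
\end{proof}

\begin{lem}\label{lem:cong}
The polynomial $b^{\exp}(z)=\prod_i(z-e^{2\pi\sqrt{-1}\,a_i})$ is a product of cyclotomic polynomials, and
\[
  b^{\exp}(z)\equiv(z^n-1)^n\pmod q.
\]
\end{lem}
\begin{proof}
We recall the determinant formula of Loeser and Sabbah \cite{LS}. For a regular holonomic complex on $\CC^\times$, the cohomology twisted by $t^s$ is finite-dimensional over $\CC(s)$ and carries the shift $s\mapsto s+1$. Write the alternating product of the determinants of the shift as $\text{const}\cdot\prod(s-\alpha)^{m_\alpha}$, and put
\[
  R(z)=\prod(z-e^{2\pi\sqrt{-1}\,\alpha})^{m_\alpha}.
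\]
Then $R$ is the ratio of the monodromy zeta functions at $0$ and at $\infty$. These are the alternating products of the characteristic polynomials of monodromy on a small and a large circle. The conventions for orientation and for the order of the ratio are universal and will not matter.

Apply this to the direct images under $f$ of the constant sheaves on $Y$, on $Y^{\mu_q}$, and on $Y'=Y\setminus Y^{\mu_q}$. From \eqref{eq:shift}, and from \eqref{eq:fixed} together with the beta integral $\Gamma(ns)^2/\Gamma(2ns)$, we get
\[
  R_Y=\left(\frac{b^{\exp}(z)}{(z^{2n}-1)^r}\right)^{(-1)^d},\qquad
  R_{Y^{\mu_q}}=\left(\frac{(z^n-1)^{2r}}{(z^{2n}-1)^r}\right)^{(-1)^r}.
\]
Monodromy is quasi-unipotent and defined over $\QQ$, which gives the first assertion. The Gysin sequence gives $R_Y=R_{Y^{\mu_q}}R_{Y'}$, and $d\equiv r\pmod 2$. So it remains to prove that $R_{Y'}\equiv1\pmod q$.

Factor $R_{Y'}=\prod_\theta R_\theta$ according to the characters $\theta$ of $\mu_q$. If $\theta\ne1$, the $\theta$-parts for $Y'$ and for $Y$ agree. The latter has no twisted cohomology, since $\eta_s$ is invariant. Thus $R_\theta=1$ for $\theta\ne1$.

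On the other hand, $\mu_q$ acts freely on $Y'$. So each $R_\theta$ is computed from the monodromy on the fibers of $Y'/\mu_q$, with coefficients in a local system of rank one over $\ZZ[\zeta_q]$. All these local systems have the same reduction modulo $1-\zeta_q$, and alternating products of characteristic polynomials commute with reduction. Hence the factor for $\theta=1$ is congruent to $1$ as well.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:J}]
Put $\alpha_i=a_i+\frac12$. As $n$ is even, Lemma \ref{lem:cong} gives
\[
  \prod_i(z-e^{2\pi\sqrt{-1}\,\alpha_i})=\prod_k\Phi_k(z)^{m_k}\equiv(z^n-1)^n\pmod q,
\]
where $\Phi_k$ is the $k$th cyclotomic polynomial. The representatives of the $\alpha_i$ in $(0,1]$ have sum $\frac12(n^2+m_1)$. By Lemma \ref{lem:b}, the $\alpha_i$ themselves are positive and have sum $\frac12n^2$. So they equal these representatives, and $m_1=0$.

If $m_k>0$, then $1/k$ is one of the $\alpha_i$, and Lemma \ref{lem:b} gives $k<2n$. In particular, the only multiple of $q$ that can occur is $q$ itself. Modulo $q$, the $\Phi_k$ with $q\nmid k$ are separable and pairwise coprime, while $\Phi_q\equiv(z-1)^n$. It follows that $m_q=1$, that $m_k=n$ for each divisor $k>1$ of $n$, and that all other $m_k$ vanish.

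So the $\alpha_i$ consist of the fractions $j/q$ $(0<j<q)$, once each, and the fractions $j/n$ $(0<j<n)$, $n$ times each. Substitute these in \eqref{eq:Jform} and use Gauss's multiplication formula.
\end{proof}

\section{Finishing the proof of Theorem \ref{thm:main}}\label{sec:finish}

For $\phi\in I^\pm(s)$ with $\Re s>1$, the Siegel Eisenstein series of $G$ is the absolutely convergent sum
\[
  E^\pm(g,\phi)=\sum_{W\in P^\pm(O)}\phi(gx_W).
\]
Let $E_\reg^\pm$ be the subsum over those $W$ with $\Delta^\pm(W)\ne0$. Unfolding and using \eqref{eq:orbit}, we get
\begin{equation}\label{eq:unfold}
  \int_{H(\CC)/H(O)}E^\pm_\reg(g,\phi)\,dg=Z^\pm(\phi,s)\sum_{m\ne0}\frac{h(m)}{N(m)^s}.
\end{equation}
The Dirichlet series is the same for both signs, by complex conjugation.

\begin{lem}\label{lem:conv}
Both sides of \eqref{eq:unfold} converge absolutely for $\Re s>1$.
\end{lem}
\begin{proof}
We may take $s$ real and $\phi=\phi^\circ_s$. By reduction theory, it suffices to show that $E^+_\reg(e^{-\lambda},\phi)\,e^{-2\sigma(\lambda)}$ is integrable over the dominant real cocharacters $\lambda$ of $T$, where $\sigma$ is again the sum of the positive roots of $H$.

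Cut this chamber into finitely many closed cones, each lying in a Weyl chamber of $G$. Fix one, and let $\mathcal N\subset G$ be the corresponding maximal unipotent subgroup. We bound separately the contribution of each Schubert cell $\mathcal NW_1$ that meets $U$. Here $W_1$ is a coordinate Lagrangian, with spinor $x_1$. Let $\tau_+$ and $-\tau_-$ be the sums of the positive and the negative $\lambda$-weights of the tangent space $\mathcal T$ at $W_1$. Then $x_1$ has weight $-(\tau_+-\tau_-)/2n$.

For $u$ in a compact subset of $\mathcal N(\CC)$, the element $e^{-\lambda}ue^{\lambda}$ stays bounded. So the sum over the whole cell is comparable to its average over $\mathcal N(\CC)/\mathcal N(O)$. That average unfolds to a constant times $\int\phi(e^{-\lambda}ux_1)\,du$, taken over the complex points of the cell. A change of variables shows that it is a constant times
\begin{equation}\label{eq:cell}
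  \exp2\bigl(\tau_+-s(\tau_+-\tau_-)\bigr)=\exp2\bigl(\tau_--(s-1)(\tau_+-\tau_-)\bigr).
\end{equation}

Now choose $u\in\mathcal N$ with $uW_1\in U$. Then $\Ad(u^{-1})$ induces an isomorphism $\fh\to\mathcal T$ that does not lower $\lambda$-weights. So for every real $t$, the space $\mathcal T$ has at most as many weights below $t$ as $\fh$ does. Integrating over $t<0$ gives $\tau_-\le\sigma(\lambda)$.

Moreover, $\tau_+>\tau_-$ when $\lambda\ne0$. Otherwise $ux_1$ would have no negative weights, and $e^{-t\lambda}ux_1$ would tend to a point with nonzero discriminant and infinite stabilizer. Thus \eqref{eq:cell}, multiplied by $e^{-2\sigma(\lambda)}$, decays exponentially on the cone.
\end{proof}

We need the following facts about Eisenstein series. By a \emph{section} we mean a family $\phi_s\in I^\pm(s)$ whose restriction to the unit vectors is a polynomial in $s$ with $G_c$-finite coefficients. Put
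\[
  \zeta^*(s)=\bigl(\sqrt{\lvert D_K\rvert}/2\pi\bigr)^s\,\Gamma(s)\,\zeta_K(s),\qquad
  \Lambda_0(s)=\prod_{l=0}^{r-1}\zeta^*(2ns-2l).
\]

\begin{prop}[cf.\ \cite{Langlands,KR,BK}]\label{prop:eis}
\begin{enumerate}[$(a)$]
\item For generic $s$, the representation $I^+(s)$ is irreducible, and there is a unique intertwining operator $M_s\colon I^+(s)\to I^-(1-s)$ with $M_s\phi_s^\circ=\phi_{1-s}^\circ$. On $G_c$-finite vectors it is rational in $s$.
\item For each section $\phi_s$ there is a polynomial $p\neq0$ such that, for every $g$, the function $p(s)\Lambda_0(s)E^+(g,\phi_s)$ is entire of finite order, and
\[
  \Lambda_0(s)E^+(g,\phi_s)=\Lambda_0(1-s)E^-(g,M_s\phi_s).
\]
\end{enumerate}
\end{prop}

Part (a), the continuation and the functional equation are the standard theory, with the normalization supplied by the Gindikin--Karpelevich formula. We recall why the assertion about $p$ holds. By (a), $\phi_s$ is obtained from $\phi^\circ_s$ by invariant derivatives with coefficients rational in $s$. By elliptic estimates it therefore suffices to treat $\phi_s^\circ$, locally uniformly in $g$.

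The poles are those of the constant term along a Borel subgroup. Each coefficient of that term is a product of factors $\zeta^*(z)/\zeta^*(z+1)$, taken over a set of roots whose span is stable under a principal nilpotent of the Levi factor $\mathrm{GL}_q$. This nilpotent raises $z$ by $1$. So the only denominators that can survive come from the tops of its $r$ Jordan blocks, and they are the factors of $\Lambda_0$. As for the order, $E^+$ is a specialization of the Borel Eisenstein series. The latter, once completed and multiplied by a polynomial, is entire of finite order, because its continuation by reduction to $\mathrm{SL}_2$ and Bochner's tube theorem preserves bounds.

Next we construct a section that sees no singular Lagrangian on either side of the functional equation.

\begin{lem}\label{lem:test}
There is a section $\phi_s\in I^+(s)$ such that $\phi_s$ vanishes where $\Delta^+=0$, $M_s\phi_s$ vanishes where $\Delta^-=0$, and
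\begin{equation}\label{eq:local}
  \frac{Z^+(\phi_s,s)}{J(s)}=\frac{Z^-(M_s\phi_s,1-s)}{J(1-s)}
\end{equation}
is a nonzero rational function $\ell(s)$.
\end{lem}
\begin{proof}
Equation \eqref{eq:local} holds for every section. Indeed, $\int\phi(gx)\,dx$ is the component of a translate of $\phi$ along the spherical vector, and $M_s$ does not change it. So \eqref{eq:coef} gives \eqref{eq:local} near $\Re s=\frac12$, and hence everywhere.

Let $D\colon I^+(s-1)\to I^+(s)$ be the product of $\Delta^-(\partial)$ and its complex conjugate. For $\Re s$ very negative, the operator
\[
  \psi\mapsto\int\lvert\pair{\cdot}{y}\rvert^{-4ns}\,\psi(y)\,dy
\]
intertwines $I^-(1-s)$ with $I^+(s)$, so for generic $s$ it is a nonzero multiple of $M_s^{-1}$. Differentiating under the integral sign by \eqref{eq:op}, we find that
\[
  M_s\circ D=c_1(s)\,\lvert\Delta^-\rvert^2\,M_{s-1},
\]
where $c_1$ is nonzero. It is rational by Proposition \ref{prop:eis}(a).

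Now fix an integer $e>n^2$, and put
\[
  \psi_s=\lvert\Delta\rvert^{2e}\phi^\circ_{s-1+e}\in I^+(s-1),\qquad\phi_s=D\psi_s.
\]
Then $\phi_s$ vanishes where $\Delta=0$, because $\Delta^-(\partial)$ has order at most $n^2$. Also $M_s\phi_s$ is divisible by $\lvert\Delta^-\rvert^2$. Applying \eqref{eq:local} to $\psi_s$, we get
\[
  \ell(s)=c_1(s)\,\frac{Z^-(M_{s-1}\psi_s,2-s)}{J(1-s)}
  =c_1(s)\,\frac{J(2-s)}{J(1-s)}\,\frac{J(s-1+e)}{J(s-1)},
\]
which is rational and nonzero by \eqref{eq:Jform}.
\end{proof}

We can now conclude. Take $\phi_s$ from Lemma \ref{lem:test} and $p$ from Proposition \ref{prop:eis}, enlarged so that $p(s)M_s\phi_s$ is polynomial in $s$. Put
\[
  \mathcal E(g,s)=e^{s^2}p(s)\Lambda_0(s)E^+(g,\phi_s)=e^{s^2}p(s)\Lambda_0(1-s)E^-(g,M_s\phi_s).
\]
Fix $t>1$. On the line $\Re s=t$ we use the first expression, and on the line $\Re s=1-t$ the second. In each, only Lagrangians of nonzero discriminant contribute. So on both lines
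\[
  \lvert\mathcal E(g,s)\rvert\le C_t\bigl(E^+_\reg(g,\phi_t^\circ)+E^-_\reg(g,\phi_t^\circ)\bigr)\qquad(g\in H(\CC)).
\]
By the Phragm\'en--Lindel\"of principle, the same bound holds between the lines. The right side is integrable by Lemma \ref{lem:conv}. Hence
\[
  \Pi(s)=\int_{H(\CC)/H(O)}\mathcal E(g,s)\,dg
\]
is entire and bounded in vertical strips.

By Theorem \ref{thm:J}, the gamma factors of $\Lambda_0$ cancel the denominator of $J$, so that
\[
  \Lambda_0(s)J(s)\sum_{m\ne0}\frac{h(m)}{N(m)^s}=C'\Lambda(s)
\]
for a constant $C'\ne0$. Combining this with \eqref{eq:unfold} and \eqref{eq:local} gives
\[
  \frac{\Pi(s)}{C'e^{s^2}p(s)\ell(s)}=\begin{cases}\Lambda(s)&\text{if }\Re s>1,\\ \Lambda(1-s)&\text{if }\Re s<0.\end{cases}
\]
The left side is meromorphic, with finitely many poles. This continues $\Lambda$, and with it $\xi$, and proves that $\Lambda(s)=\Lambda(1-s)$. The formula also shows that $\Lambda$ has finite order in each strip $1-t\le\Re s\le t$. Being bounded on the edges, it is bounded inside, away from its poles.
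\qed

\begin{thebibliography}{99}
\small
\bibitem{BB} A.~Beilinson and J.~Bernstein, Localisation de $\fg$-modules, \emph{C.~R.~Acad.~Sci.~Paris} 292 (1981).
\bibitem{Bernstein} J.~Bernstein, The analytic continuation of generalized functions with respect to a parameter, \emph{Funct.~Anal.~Appl.} 6 (1972).
\bibitem{Bhargava} M.~Bhargava, Higher composition laws III and IV, \emph{Ann.~of Math.} 159 (2004) and 167 (2008).
\bibitem{Bien} F.~Bien, \emph{$\DD$-modules and spherical representations}, Princeton University Press, 1990.
\bibitem{BK} A.~Braverman and D.~Kazhdan, Normalized intertwining operators and nilpotent elements in the Langlands dual group, \emph{Mosc.~Math.~J.} 2 (2002).
\bibitem{CSS} S.~Caracciolo, A.~Sokal and A.~Sportiello, Algebraic/combinatorial proofs of Cayley-type identities for derivatives of determinants and pfaffians, \emph{Adv.~in Appl.~Math.} 50 (2013).
\bibitem{Chang} K.~Chang, Hurwitz spaces, Nichols algebras, and Igusa zeta functions, arXiv:2306.10446.
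\bibitem{Goncharov} A.~Goncharov, Constructions of Weil representations of some simple Lie algebras, \emph{Funct.~Anal.~Appl.} 16 (1982).
\bibitem{HLV} I.~Heckenberger, A.~Lochmann and L.~Vendramin, Nichols algebras with many cubic relations, arXiv:1212.4330.
\bibitem{KN} G.~Kempf and L.~Ness, The length of vectors in representation spaces, in Lecture Notes in Math.~732, Springer, 1979.
\bibitem{Knapp} A.~Knapp, \emph{Representation theory of semisimple groups}, Princeton University Press, 1986.
\bibitem{KR} S.~Kudla and S.~Rallis, Poles of Eisenstein series and $L$-functions, in \emph{Festschrift in honor of I.~I.~Piatetski-Shapiro}, Part II, 1990.
\bibitem{Langlands} R.~Langlands, \emph{On the functional equations satisfied by Eisenstein series}, Lecture Notes in Math.~544, Springer, 1976.
\bibitem{LS} F.~Loeser and C.~Sabbah, \'Equations aux diff\'erences finies et d\'eterminants d'int\'egrales de fonctions multiformes, \emph{Comment.~Math.~Helv.} 66 (1991).
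\bibitem{Milne} J.~Milne, \emph{Arithmetic duality theorems}, 2nd ed., 2006.
\bibitem{Nakagawa} J.~Nakagawa, On the relations among the class numbers of binary cubic forms, \emph{Invent.~Math.} 134 (1998).
\bibitem{NSW} J.~Neukirch, A.~Schmidt and K.~Wingberg, \emph{Cohomology of number fields}, 2nd ed., Springer, 2008.
\bibitem{OD} E.~O'Dorney, A remarkable identity in class numbers of cubic rings, arXiv preprint, 2016.
\bibitem{OD2} E.~O'Dorney, Composed varieties and reflection theorems of Ohno--Nakagawa type, arXiv:2111.09784.
\bibitem{OD3} E.~O'Dorney, Reflection theorems of Ohno--Nakagawa type for quartic rings and pairs of $n$-ary quadratic forms, arXiv:2204.10924.
\bibitem{Ohno} Y.~Ohno, A conjecture on coincidence among the zeta functions associated with the space of binary cubic forms, \emph{Amer.~J.~Math.} 119 (1997).
\bibitem{Rizzoli} A.~Rizzoli, Generic stabilizers for simple algebraic groups acting on orthogonal and symplectic Grassmannians, arXiv:2308.08214.
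\bibitem{FSato} F.~Sato, Eisenstein series on weakly spherical homogeneous spaces of $\mathrm{GL}(n)$, \emph{Tohoku Math.~J.} 50 (1998).
\bibitem{SS} M.~Sato and T.~Shintani, On zeta functions associated with prehomogeneous vector spaces, \emph{Ann.~of Math.} 100 (1974).
\bibitem{Shintani} T.~Shintani, On Dirichlet series whose coefficients are class numbers of integral binary cubic forms, \emph{J.~Math.~Soc.~Japan} 24 (1972).
\bibitem{WY} D.~Wright and A.~Yukie, Prehomogeneous vector spaces and field extensions, \emph{Invent.~Math.} 110 (1992).
\end{thebibliography}

\end{document}
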